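\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cT}{\mathcal T}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\br}{\mathbf r}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{Nonlinear Instability of Planar Detonation Waves\\ under Localized Perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
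Since Erpenbeck's work of 1962, a planar Zeldovich--von Neumann--D\"oring detonation has been called unstable when the linearized reactive Euler equations have a growing normal mode. We show that this criterion is correct for the nonlinear equations. In any dimension, if the leading shock is uniformly stable and a growing mode exists, then compactly supported perturbations of size $\delta$ in any Sobolev norm change the speed of the front by a fixed amount in a time of order $\ln(1/\delta)$, while the flow behind the front remains classical. Overdriven, Chapman--Jouguet and eigenvalue detonations are all covered. We also construct growing modes for Chapman--Jouguet waves in an ideal gas with Arrhenius kinetics, under explicit algebraic conditions that hold for the standard benchmark parameters. These self-sustained detonations are therefore nonlinearly unstable in two or more dimensions. Our starting point is an idea of Jiang--Jiang--Jiang for the Rayleigh--Taylor problem: localize a periodic mode whose growth rate is almost the largest one.
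\end{abstract}

\section{Introduction}

A detonation is a shock wave that ignites the gas it crosses and is driven by the heat released behind it. Zeldovich, von Neumann and D\"oring (ZND) described it as a steady planar wave. Such a wave is seldom observed in gases, where the front pulsates or breaks up into cells \cite{FD}. The accepted explanation is that the planar wave is unstable, and it rests on linearization. The purpose of this article is to prove the instability for the full equations. We formulate the problem first, and discuss earlier work and our results in Section \ref{s:main}.

\subsection{Model for reacting compressible flows}

In $\R^d$, $d\ge1$, the reactive Euler equations are
\begin{equation}\label{euler}
\begin{cases}
\rho_t+\operatorname{div}(\rho u)=0,\\
(\rho u)_t+\operatorname{div}(\rho u\otimes u)+\nabla p=0,\\
(\rho e+\frac12\rho|u|^2)_t+\operatorname{div}\big((\rho e+\frac12\rho|u|^2+p)u\big)=0,\\
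(\rho Y)_t+\operatorname{div}(\rho Y\otimes u)=\rho r.
\end{cases}
\end{equation}
Here $Y\in\R^n$ lists the mass fractions of the reactants. The internal energy $e(\rho,S,Y)$, which includes the chemical energy, and the reaction rate $r(\rho,S,Y)$ are smooth. The pressure is $p=\rho^2e_\rho$, and the temperature $\theta=e_S$ and the squared sound speed $c^2=p_\rho$ are positive. We abbreviate \eqref{euler} as $U_t+\sum_j\partial_jf_j(U)=G(U)$, where $U\in\R^N$, $N=d+n+2$, and put $A_j=f_j'$.

The front is a shock $x_1=\varphi(t,y)$, $y=(x_2,\dots,x_d)$. Ahead of it, in $x_1<\varphi$, the gas does not react and has a constant state $U_-$ with velocity $(D,0,\dots,0)$, $D>c_-$. Behind it \eqref{euler} holds, and on it
\begin{equation}\label{RH}
\varphi_t\,(U-U_-)+\sum_{j\ge2}\partial_j\varphi\,\big(f_j(U)-f_j(U_-)\big)=f_1(U)-f_1(U_-).
\end{equation}
The normal speed of the front relative to the unburnt gas is
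\[
D_{\rm n}=(D-\varphi_t)/\sqrt{1+|\nabla_y\varphi|^2}.
\]
A \emph{ZND wave} is a steady solution $\varphi=0$, $U=\bar U(x_1)$, with velocity $(\bar u,0,\dots,0)$. We make the following assumptions.
\begin{itemize}
\item[(A1)] $\bar U$ is smooth on $[0,\infty)$ and tends to a state $U_\infty$, all its derivatives tend to $0$, and $\bar\rho,\bar u,\bar c$ have positive lower bounds. The function $\bar u-\bar c$ is negative at $0$ and has at most one zero (a \emph{sonic point}), where its derivative is positive.
\item[(A2)] $Y_\infty=0$, $r(\rho,S,0)\equiv0$, and $\partial_Yr(U_\infty)$ has no eigenvalue with positive real part.
\end{itemize}
The wave is \emph{overdriven} if $u_\infty<c_\infty$, and \emph{Chapman--Jouguet} (CJ) if it is subsonic for finite $x_1$ and $u_\infty=c_\infty$. It is an \emph{eigenvalue} detonation if it has a sonic point. The last two kinds describe self-sustained detonations.

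The matrix $A_1(\bar U(0))$ is invertible. So near the planar wave \eqref{RH} is equivalent to $U=\cH(\nabla\varphi)$, where $\nabla\varphi=(\varphi_t,\nabla_y\varphi)$, $\cH$ is smooth and $\cH(0)=\bar U(0)$. Our last assumption is Majda's uniform stability condition for the leading shock with frozen chemistry.
\begin{itemize}
\item[(A3)] For $\Re\tau>0$, $\xi\in\R^{d-1}$, $\varphi\in\C$, and every decaying solution on $x>0$ of $\tau v+A_1v'+i\sum_{j\ge2}\xi_jA_jv=0$, with the matrices frozen at $\bar U(0)$, one has, with a uniform constant,
\[
|v(0)|+|(\tau,\xi)||\varphi|\le C\,|v(0)-\varphi\,\cH'(0)(\tau,i\xi)|.
\]
\end{itemize}
This is the standard hypothesis for local well-posedness \cite{Ma,Me,CJLW}. It holds for every compressive shock in an ideal polytropic gas \cite{Ma}, \cite[Chapter 15]{BS}.

\subsection{Reformulation of the ZND model}

Fix $\chi\in C_c^\infty([0,1))$ equal to $1$ near $0$. We flatten the front by
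\[
x_1=x+\Phi,\qquad \Phi=\chi(x)\varphi(t,y),
\]
and write $U=\bar U(x)+w(t,x,y)$ for $x>0$ and $W=(w,\varphi)$. Let
\begin{equation}\label{L}
L[W]=\partial_t+\frac{A_1(U)-\Phi_t-\sum_{j\ge2}\partial_j\Phi\,A_j(U)}{1+\Phi_x}\,\partial_x+\sum_{j\ge2}A_j(U)\partial_j .
\end{equation}
For small $W$ the free boundary problem becomes
\begin{equation}\label{N}
\cN(W):=\big(L[W]U-G(U),\ U|_{x=0}-\cH(\nabla\varphi)\big)=0 .
\end{equation}
The function $\bar U(x+\Phi)$ solves the interior equation for every $\varphi$. Hence, in terms of $v=w-\Phi\bar U'$,
\[
\cN'(0)W=(\cL v,\cB W),\qquad \cB W:=w|_{x=0}-\cH'(0)\nabla\varphi,
\]
where $\cL v=v_t+(A_1(\bar U)v)_x+\sum_{j\ge2}A_j(\bar U)\partial_jv-G'(\bar U)v$.

For $\zeta=(\tau,\xi)$ put $e_\zeta=e^{\tau t+i\xi\cdot y}$ and $\cL(\zeta)=e_\zeta^{-1}\cL e_\zeta$, acting on functions of $x$. Normal modes are the solutions of
\begin{equation}\label{T}
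\cT(\zeta)(v,\varphi):=\big(\cL(\zeta)v,\ v(0)-\varphi\beta(\zeta)\big)=0,\qquad
\beta(\zeta):=\cH'(0)(\tau,i\xi)-\bar U'(0).
\end{equation}
Let $Z$ be the set of $\zeta$ with $\Re\tau>0$ and $\xi\in\R^{d-1}$ for which \eqref{T} has a nonzero solution with $v\in H^\infty(\R_+)$. If there is no sonic point, $v\in L^2$ is enough, by Lemma \ref{fred}. Thus $Z$ is the set of unstable zeros of Erpenbeck's stability function. The wave is \emph{spectrally unstable} if $Z\ne\emptyset$, and then
\[
\Lambda:=\sup\{\Re\tau:(\tau,\xi)\in Z\}.
\]

\subsection{Relevant progress and the main results}\label{s:main}

The problem \eqref{T} was introduced by Erpenbeck \cite{E62}. Numerical work has found growing modes for wide ranges of parameters \cite{LS,SS,Sh}, and their nonlinear development has been studied by formal asymptotics and simulation \cite{BMR}. Erpenbeck \cite{E66} also discovered that sound waves trapped behind the front can produce growing modes of arbitrarily short transverse wavelength. Lafitte--Williams--Zumbrun \cite{LWZ} made this rigorous for overdriven waves. See \cite{Z} for a survey.

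Less is known about the nonlinear equations. Short-time existence of curved fronts was proved in \cite{CJLW}. With viscosity, in one dimension, Texier--Zumbrun \cite{TZ} obtained nonlinear stability and Hopf bifurcation from spectral hypotheses. For scalar balance laws, nonlinear instability of discontinuous waves was proved by Duch\^ene--Rodrigues \cite{DR}. Blochas--Wheeler \cite{BW} showed that small perturbations of one-dimensional ZND waves can form singularities away from the front, a mechanism unrelated to \eqref{T}. To justify Erpenbeck's criterion one should therefore show that \emph{the front itself} departs from steady motion while the flow is still regular. To our knowledge this has not been done for \eqref{euler} in any dimension, and no CJ wave has been proved to be unstable in this sense.

There are several obstacles. The problem is quasilinear and hyperbolic, with a free boundary. For $d\ge2$ the modes have infinite energy, and since $Z$ can be unbounded, $\Lambda$ need not be attained. For self-sustained waves the equation \eqref{T} is singular. The lack of finite energy modes also arises in the viscous Rayleigh--Taylor problem in a slab. There Jiang--Jiang--Jiang \cite{JJJ} took a horizontally periodic mode with an almost largest growth rate, cut it off at a large scale, and used the result as an approximate solution. We adapt this idea to detonations.

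We use the following notation.

(1) $a\lesssim b$ means $a\le Cb$, and $a\asymp b$ means $a\lesssim b\lesssim a$. The symbol $\nabla\Phi$ includes the $t$-derivative. If $d=1$, the variables $y,\xi$ are absent and norms in $y$ are absolute values.

(2) $\|W(t)\|_s=\|w(t)\|_{H^s(\R^d_+)}+\|\varphi(t)\|_{H^{s+1}(\R^{d-1})}$, and $\|W\|_{\rm Lip}$ is the space-time $W^{1,\infty}$ norm of $(w,\nabla\Phi)$.

(3) Given a final time $T$ and $\lambda\ge1$, let
\[
\|w\|_{s,\lambda}=\sum_{|a|\le s}\lambda^{s-|a|}\|e^{-\lambda(t-T)}\partial^a_{t,x,y}w\|_{L^2(t<T,\,x>0)},
\]
and let $|\cdot|_{s,\lambda}$ be the analogous norm on $x=0$. For $W=(w,\varphi)$ and data $F=(f,g)$ put
\[
\tn{W}_{s,\lambda}=\lambda^{1/2}\|w\|_{s,\lambda}+|w|_{s,\lambda}+|\varphi|_{s+1,\lambda},\qquad
[F]_{s,\lambda}=\lambda^{-1/2}\|f\|_{s,\lambda}+|g|_{s,\lambda}.
\]
The class of $W$, or of $F$, for which these norms are finite for all $s,\lambda$ is denoted by $\cS_T$.

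\begin{thm}\label{main}
Let $d\ge1$, and let a ZND wave satisfy (A1)--(A3) and be spectrally unstable. Then $\Lambda<\infty$. Given $\sigma\in(\Lambda/2,\Lambda)$, an integer $s_1\ge d+3$ and $\eta>0$, there are $\varepsilon>0$ and a ball $\mathbb B\subset\R^{d-1}$ with the following properties.
\begin{enumerate}
\item[(1)] For every integer $s\ge s_1$ and all sufficiently small $\delta>0$, problem \eqref{N} has a compactly supported solution $W\in H^{s_1}\times H^{s_1+1}$ on the time interval $[0,T^\delta]$, where $T^\delta=\sigma^{-1}\ln(C_s/\delta)$, such that
\[
\|W(0)\|_s\le\delta,\qquad\|W\|_{\rm Lip}\le\eta,
\]
and at $t=T^\delta$
\begin{equation}\label{escape}
\|D_{\rm n}-D\|_{L^2(\mathbb B)}\ge\varepsilon,\quad
\|w|_{x=0}\|_{L^2(\mathbb B)}\ge\varepsilon,\quad\text{and, if }d\ge2,\quad
\|\nabla_y\varphi\|_{L^2(\mathbb B)}\ge\varepsilon .
\end{equation}
\item[(2)] Problem \eqref{N} has a solution $W\in H^{s_1}\times H^{s_1+1}$ on $(-\infty,0]$ with $\|W\|_{\rm Lip}\le\eta$, which satisfies \eqref{escape} at $t=0$, and $\|W(t)\|_s=O(e^{\sigma t})$ as $t\to-\infty$ for every $s$.
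\end{enumerate}
\end{thm}

The second result has no spectral hypothesis. It concerns the standard model
\begin{equation}\label{ideal}
p=\rho\theta,\qquad e=\frac{\theta}{\gamma-1}+qY,\qquad r=-K_0Ye^{-E/\theta},\qquad Y_-=1,
\end{equation}
where $n=1$, $\gamma>1$ and $q,K_0,E>0$. Put
\[
\alpha=\frac{c_-^2}{D^2},\qquad
M_+=\Big(\frac{\gamma-1+2\alpha}{2\gamma-(\gamma-1)\alpha}\Big)^{1/2},\qquad
\varrho=\frac{2-\gamma-3\alpha}{\gamma+\alpha}.
\]
Here $M_+$ is the Mach number just behind the shock.

\begin{thm}\label{CJ}
Let $d\ge2$. The Chapman--Jouguet wave of \eqref{ideal} satisfies (A1)--(A3). If
\begin{equation}\label{cond}
\varrho>0,\qquad E>\theta_*:=\frac{(\gamma+2)(\gamma+\alpha)^2}{4\alpha(\gamma+1)^2}\,\theta_-,\qquad \varrho^2+\alpha\ne2M_+\varrho,
\end{equation}
then it is spectrally unstable, and hence nonlinearly unstable in the sense of Theorem \ref{main}.
\end{thm}

\begin{rem}
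The first condition in \eqref{cond} says that $\gamma<2$ and $D^2/c_-^2>3/(2-\gamma)$. The second says that the activation energy exceeds the temperature at one particular point of the reaction zone. For given $\gamma$, the third fails for at most seven values of $\alpha$, as one sees by squaring and clearing denominators. In the benchmark case $\gamma=1.2$, $q=50\,\theta_-$ of \cite{LS,BMR}, one has $\alpha\approx0.02588$, $\varrho\approx0.5893$, $\varrho^2+\alpha\approx0.3731$, $2M_+\varrho\approx0.3821$ and $\theta_*\approx9.598\,\theta_-$. So the CJ wave is nonlinearly unstable for every $E\ge10\,\theta_-$.
\end{rem}

\begin{rem}
The quantities in \eqref{escape} vanish for all translates of the planar wave, so the instability is orbital. They also give pointwise lower bounds, and $\varepsilon$ does not depend on $s$. In the solution of part (2) every burning particle has crossed the front, so $Y$ obeys all constraints preserved by the kinetics, such as $0<Y\le1$ for \eqref{ideal}. We do not track these constraints in part (1). We make no claim about the fully developed cellular pattern.
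\end{rem}

The proof has five steps. In Section \ref{s:lin} we study \eqref{T}, select modes with an almost largest growth rate, and prove the spectral assertion of Theorem \ref{CJ}. Section \ref{s:en} contains the energy inequalities. In Section \ref{s:app} we localize the modes along the front. Since $2\sigma>\Lambda$, no interaction of the selected modes is resonant, and the approximation can be improved to infinite order. This is needed because our energy inequalities have a rate that may be much larger than $\Lambda$. We remove the error in Section \ref{s:err}, and in Section \ref{s:esc} we cut off to compact support and find the escape times.

Several other ideas are borrowed. High order approximations and wave packets come from Grenier \cite{G}, see also \cite{RT}, and solving from infinite time around such an approximation is done in \cite{DM}. The estimate at a sonic point is the analogue of the red-shift estimate for black holes \cite{Wa}. The acoustic mechanism behind Theorem \ref{CJ} and its turning point analysis are those of \cite{E66,LWZ}. What we add there is an argument, based on Harnack's inequality, that needs no asymptotics near the sonic end state. It is in the spirit of the passage from quasimodes to resonances in \cite{TaZ}.

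\section{Linear instability}\label{s:lin}

\subsection{Growing modes}

In the variables $(p,u,S,Y)$ the system \eqref{euler} reads
\begin{equation}\label{prim}
D_tp+\rho c^2\operatorname{div}u=H,\qquad\rho D_tu+\nabla p=0,\qquad D_tS=H_S,\qquad D_tY=r,
\end{equation}
where $D_t=\partial_t+u\cdot\nabla$, and $H,H_S$ are linear in $r$ with smooth coefficients. In this section we describe a perturbation by
\[
v=\big(\delta p/(\bar c\sqrt{\bar\rho}),\ \sqrt{\bar\rho}\,\delta u,\ \delta S,\ P\delta Y\big),
\]
where $P$ is a constant invertible real matrix and the components are numbered from $0$. Then
\begin{gather*}
\cL(\zeta)=\tau+A\partial_x+i\sum_{j\ge2}\xi_jB_j+C(x),\\
A=\bar uI+\bar c(\mathbf e_0\otimes\mathbf e_1+\mathbf e_1\otimes\mathbf e_0),\qquad
B_j=\bar c(\mathbf e_0\otimes\mathbf e_j+\mathbf e_j\otimes\mathbf e_0),
\end{gather*}
with $C$ real. The matrix $A$ is diagonal in a constant orthonormal basis, with simple eigenvalues $\bar u\pm\bar c$ and the eigenvalue $\bar u$ of multiplicity $N-2$. Solutions of $\cL(\zeta)v=0$ satisfy
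\begin{equation}\label{flux}
J'=v^*(\Gamma-2\Re\tau)v,\qquad J:=v^*Av,\qquad\Gamma:=A'-C-C^\top .
\end{equation}
By (A2), only the last $n$ columns of $C(\infty)$ can be nonzero, and the lower right block is $-P\,\partial_Yr\,P^{-1}$. Given $\kappa>0$, first choose $P$ so that the symmetric part of $P\,\partial_Yr\,P^{-1}$ is at most $\kappa/4$. Then multiply $P$ by a large number, which makes the other block small. In this way,
\begin{equation}\label{Gam}
\Gamma\le\kappa\quad\text{for all large }x.
\end{equation}

Let $\mathcal X^s=\{v\in H^s(\R_+):Av'\in H^s(\R_+)\}$, with the graph norm. By Friedrichs' lemma, $C_c^\infty([0,\infty))$ is dense in $\mathcal X^s$.

\begin{lem}\label{fred}
There is an integer $s_0\ge0$, equal to $0$ if there is no sonic point, such that for $s\ge s_0$, $\Re\tau>0$ and $\xi\in\R^{d-1}$, the operator $\cT(\zeta):\mathcal X^s\times\C\to H^s\times\C^N$ is Fredholm of index zero. Its kernel is independent of $s$. It is trivial if $\zeta\notin Z$, and is spanned by one vector $(v_\zeta,1)$ if $\zeta\in Z$.
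\end{lem}

\begin{proof}
(1) We first show that, for some $X$,
\begin{equation}\label{semi}
\|v\|_{H^s}\lesssim\|\cL(\zeta)v\|_{H^s}+\|v\|_{L^2(0,X)} .
\end{equation}
If $v$ is supported far out, pair $\partial_x^j\cL(\zeta)v$ with $\partial_x^jv$ for $j\le s$. Since the derivatives of the coefficients tend to zero, \eqref{Gam} with $\kappa=\Re\tau$ gives $\|v\|_{H^s}\lesssim\|\cL(\zeta)v\|_{H^s}$. On a compact interval where $A$ is invertible, the equation bounds $v$ in $H^{s+1}$ by the right side of \eqref{semi}.

Now let $v$ be supported near a sonic point. Put $a=\bar u-\bar c$, let $v^\flat$ be the component of $v$ for this eigenvalue, and let $\tilde v$ be the rest. The equations for $\tilde v$ give $\|\tilde v\|_{H^s}\lesssim\|\cL(\zeta)v\|_{H^s}+\|v\|_{H^{s-1}}$. In the remaining equation the coefficient of $v^\flat$ is $\tau+c_0(x)$, with $c_0$ independent of $\zeta$ and $P$. Differentiating $s$ times and pairing with $\partial_x^sv^\flat$, we get
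\[
\inf\big(\Re\tau+(s-\tfrac12)a'+c_0\big)\,\|\partial_x^sv^\flat\|_{L^2}\lesssim\|\cL(\zeta)v\|_{H^s}+\|\tilde v\|_{H^s}+\|v\|_{H^{s-1}},
\]
with the infimum over the support. It is positive for $s\ge s_0$ if $s_0\ge1$ is large, because $a'>0$ there. A partition of unity which is locally constant near the sonic point and near infinity, together with interpolation, yields \eqref{semi}.

(2) The restriction $\mathcal X^s\to L^2(0,X)$ is compact. So $\cL(\zeta)$ is semi-Fredholm, and its index is independent of $\zeta$. The estimate \eqref{semi} persists if $C$ is multiplied by a number in $[0,1]$. We may thus compute the index with $C=0$, $\xi=0$ and $\tau$ real and large, when the system splits into scalar operators $\tau+a\partial_x$. For the $N-1$ positive speeds $a$, the operator is onto and has a one-dimensional kernel. For $a=\bar u-\bar c$ we have $a(0)<0$, so the operator is injective by the energy identity. It is also onto: the forward flow $\psi_t$ of $-a\partial_x$ preserves $\R_+$, and $\int_0^\infty e^{-\tau t}f\circ\psi_t\,dt$ is a preimage of $f$. Hence $\cL(\zeta)$ has index $N-1$. The operator $\cT(\zeta)$ has one more unknown and $N$ more conditions, so its index is zero.

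(3) As $s$ increases the kernel can only shrink. The dimension of the cokernel can only grow, since $H^{s+1}$ is dense in $H^s$. The two dimensions are equal, so the kernel is independent of $s$. If $(v,0)$ is in the kernel, then $v(0)=0$, and $v$ vanishes up to the sonic point $x_s$, if there is one. Then $v$ vanishes to infinite order at $x_s$ and $|v'|\lesssim|v|/|x-x_s|$ nearby, so $v\equiv0$.
\end{proof}

\subsection{Modes with an almost largest growth rate}

For $\zeta\in Z$ put $W_\zeta=(v_\zeta+\chi\bar U',1)$, in the original variables. Then $\cN'(0)(e_\zeta W_\zeta)=0$. With $\bar\zeta:=(\bar\tau,-\xi)$ we have $\bar\zeta\in Z$ and $W_{\bar\zeta}=\overline{W_\zeta}$.

\begin{pro}\label{modes}
Assume (A1)--(A3) and $Z\neq\emptyset$. Then $\Lambda<\infty$, and $\zeta\mapsto W_\zeta$ is continuous from $Z$ to $H^s\times\C$ for every $s$. For each $\sigma\in(0,\Lambda)$ there are a compact set $K\subset Z\cap\{\Re\tau\ge\sigma\}$, invariant under $\zeta\mapsto\bar\zeta$, a closed ball $\mathbb B_0\subset\R^{d-1}$, and a Borel function $\tau(\xi)$ with $(\tau(\xi),\xi)\in K$ for $\xi\in\mathbb B_0$. If $d\ge2$, then $0\notin\mathbb B_0$.
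\end{pro}

\begin{proof}
We use the estimate \eqref{lin0} of Section \ref{s:en}, which does not depend on the present section. Suppose that $\zeta\in Z$ and $\Re\tau>\lambda_0$. Take $0\ne\chi_0\in C_c^\infty(\R^{d-1})$ and, as in \cite{JJJ}, consider
\[
W^l=l^{-(d-1)/2}\chi_0(y/l)\,e_\zeta W_\zeta\qquad(t\le0).
\]
The norm $\tn{W^l}_{0,\lambda_0}$ is finite and bounded below, while $[\cN'(0)W^l]_{0,\lambda_0}=O(1/l)$. This contradicts \eqref{lin0}, so $\Lambda\le\lambda_0$.

Let $\zeta^0=(\tau^0,\xi^0)\in Z$ and fix $s\ge s_0$. By Lemma \ref{fred} and the Lyapunov--Schmidt reduction, $Z$ is given near $\zeta^0$ by the vanishing of a scalar holomorphic function $V$, and on $Z$ the kernel is spanned by the values of a holomorphic vector function. This proves the continuity. Since $\cT(\tau,\xi^0)$ is invertible for $\Re\tau>\Lambda$, the analytic Fredholm theorem shows that $\tau^0$ is an isolated zero of $V(\cdot,\xi^0)$.

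Choose $\zeta^0$ with $\Re\tau^0>\sigma$, and a small closed disc about $\tau^0$ in $\Re\tau>\sigma$. By Rouch\'e's theorem, for real $\xi$ near $\xi^0$ the zeros of $V(\cdot,\xi)$ in the disc form a nonempty finite set that depends continuously on $\xi$. Let $\tau(\xi)$ be its largest element in the lexicographic order, which is a Borel function. Take for $\mathbb B_0$ a small ball of such $\xi$, avoiding $0$ if $d\ge2$. Take for $K$ the closure of the graph over $\mathbb B_0$, together with its conjugate.
\end{proof}

\subsection{Growing modes of Chapman--Jouguet waves}

In this subsection we consider the CJ wave of \eqref{ideal}. We drop the bars and write $M=u/c$, $\Delta=c^2-u^2$ and $u_{\rm s}=(\gamma+\alpha)D/(\gamma+1)$. Conservation of mass, momentum and energy gives
\begin{equation}\label{profile}
\Delta=(\gamma+1)u(u_{\rm s}-u),\qquad u=u_{\rm s}-\Big(\frac{2(\gamma-1)qY}{\gamma+1}\Big)^{1/2},\qquad u(0)=2u_{\rm s}-D .
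\end{equation}
The function $\sqrt Y$ solves the smooth autonomous equation $(\sqrt Y)'=-K_0e^{-E/\theta}\sqrt Y/(2u)$. Hence $u'>0$, and (A1) and (A2) hold. With frozen chemistry $Y$ is a passive scalar that is continuous across the shock, so (A3) follows from the result for the ideal gas quoted above.

Note that $\varrho=1-2u(0)/u_{\rm s}$. If $\varrho>0$, then $\Delta$ increases up to the point $x_m>0$ where $u=u_{\rm s}/2$, and decreases to $0$ afterwards. At $x_m$ we have $M^2=1/(\gamma+2)$ and $\theta=\theta_*$. Theorem \ref{CJ} therefore follows from Theorem \ref{main} and the next statement.

\begin{pro}\label{spec}
If $d\ge2$ and \eqref{cond} holds, then $Z\ne\emptyset$ and
\[
\Lambda\ge\cG_*:=\frac{\gamma^2-1}{2(\gamma+2)}\Big(\frac E{\theta_*}-1\Big)u'(x_m)>0 .
\]
\end{pro}

\begin{proof}
Fix $\kappa\in(0,\cG_*)$ and choose $P$ so that \eqref{Gam} holds. We look for points of $Z$ of the form
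\[
\tau=ik\omega+z,\qquad\xi=(k,0,\dots,0),\qquad k\to\infty,
\]
with $z$ bounded and $\Re z>\kappa$. Here $\omega>0$ satisfies $\Delta(0)<\omega^2<\omega_*^2:=\Delta(x_m)$ and will be fixed below. Let $x_a<x_m<x_b$ be the two solutions of $\Delta=\omega^2$. Let $v(x;z)$ be the solution of $\cL(\zeta)v=0$ with $v(0)=\beta(\zeta)/(ik)$. It is entire in $z$ and satisfies
\begin{equation}\label{ode}
v'=ik\mathsf Mv-A^{-1}(z+C)v,\qquad\mathsf M=-A^{-1}(\omega+B_2).
\end{equation}

(1) \emph{The acoustic modes.} The determinant of $mA+\omega+B_2$ is
\[
(\omega+um)^{N-2}\big((\omega+um)^2-c^2(1+m^2)\big).
\]
So $\mathsf M$ has the semisimple eigenvalue $-\omega/u$ of multiplicity $N-2$, and two acoustic eigenvalues, always different from $-\omega/u$:
\[
m_\pm=m_0\mp\sqrt Q,\qquad m_0=\frac{\omega u}\Delta,\qquad Q=\frac{c^2(\omega^2-\Delta)}{\Delta^2}.
\]
The linear forms
\[
h_1=\delta p,\qquad h_2=\rho c^2(u\,\delta u_2-\omega\,\delta u_1)/\Delta
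\]
vanish on the eigenspace of $-\omega/u$, and $h_2=h_1\circ(\mathsf M-m_0)$. Complete them by smooth coordinates $\tilde h$ of the spectral projection onto that eigenspace. For $h=(h_1,h_2,\tilde h)$, on compact intervals, \eqref{ode} becomes
\begin{equation}\label{block}
h'=ik\operatorname{diag}\left(m_0+\begin{pmatrix}0&1\\Q&0\end{pmatrix},\,-\frac\omega u\right)h+O(1)h .
\end{equation}

On $[0,x_a)$ we have $Q>0$. The acoustic eigenvectors $\br_\pm$ are multiples of $(1,\mathbf n,0,0)$, with the unit vector $\mathbf n=-c(m_\pm,1,0,\dots,0)/(\omega+um_\pm)$. We normalize them by $\br_\pm^\top A\br_\pm=\pm1$. Since
\[
\frac{\br_\pm^\top A\br_\pm}{|\br_\pm|^2}=u+c\,\mathbf n_1=\pm\frac{\Delta\sqrt Q}{\omega+um_\pm},
\]
this means that
\begin{equation}\label{rr}
|\br_\pm|^2=\frac{\omega+um_\pm}{\Delta\sqrt Q}\asymp Q^{-1/2},\qquad\frac{|\br_+|}{|\br_-|}=1+O(\sqrt Q).
\end{equation}

(2) \emph{Amplification along a trapped ray.} Put
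\[
dt_\pm=|\br_\pm|^2dx,\qquad\cG_\pm=\frac{\br_\pm^\top\Gamma\br_\pm}{2|\br_\pm|^2},\qquad t_\omega=\sum_\pm\int_0^{x_a}dt_\pm .
\]
The first two equations of \eqref{prim} linearize to
\begin{gather*}
(\partial_t+u\partial_x)\delta p+\gamma p\operatorname{div}\delta u+p'\delta u_1+\gamma u'\delta p=\delta H,\\
\rho(\partial_t+u\partial_x)\delta u+\nabla\delta p+(\rho\,\delta u_1+u\,\delta\rho)u'\,\mathbf e_1=0 .
\end{gather*}
Here $H=(\gamma-1)qK_0\rho Ye^{-E/\theta}$, and on the profile $p'=-\rho uu'$ and $H=\gamma p(1-M^2)u'$. If $\delta S=\delta Y=0$, then $\delta\rho=\delta p/c^2$ and $\delta H=H(1+(\gamma-1)E/\theta)\,\delta p/(\gamma p)$. Multiply the two equations by $2\delta p/(\gamma p)$ and $2\delta u$. The cross terms cancel, and for such real $v$ we find
\[
v^\top\Gamma v=u'\Big\{\Big[1+\gamma M^2-2\gamma+2(1-M^2)\Big(1+(\gamma-1)\frac E\theta\Big)\Big]v_0^2-2v_1^2\Big\}.
\]
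As $(x,\omega)\to(x_m,\omega_*)$ we have $m_\pm\to m_0$, so $\mathbf n_1\to-M$. With $M^2=1/(\gamma+2)$ the last formula gives $\cG_\pm\to\cG_*$.

Let $b_\pm$ be the coefficients of $\br_\pm(0)$ in $\lim_{k\to\infty}v(0)$, which is the linearized state behind a shock with $\varphi_t=\omega$ and $\nabla_y\varphi=(1,0,\dots,0)$. Across an ideal gas shock the normal velocity drops by $2(D_{\rm n}-c_-^2/D_{\rm n})/(\gamma+1)$, and the pressure rises by $\rho_-D_{\rm n}$ times this amount. Hence, at $x=0$,
\[
\delta p=-\frac{4\rho u\omega}{\gamma+1},\qquad\delta u_1=\frac{2(1+\alpha)\omega}{\gamma+1},\qquad u\,\delta u_2=u(D-u)=\frac{2\Delta}{\gamma+1}.
\]
The coefficient $b_\pm$ is proportional to $\sqrt Q\,h_1\mp h_2$, and so to
\[
2M_+\varrho_\omega\mp(\varrho_\omega^2+\alpha),\qquad\varrho_\omega=\sqrt{1-\Delta(0)/\omega^2},
\]
with a factor that is continuous and nonzero up to $\omega=\omega_*$. By \eqref{profile}, $\varrho_{\omega_*}=\varrho$. Thus \eqref{cond} implies that $b_+$ and $b_-$ have nonzero limits as $\omega\uparrow\omega_*$.

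The function $\omega_*^2-\Delta$ has a double zero at $x_m$. By \eqref{rr}, $t_\omega\to\infty$ as $\omega\uparrow\omega_*$, while the contribution from outside any neighbourhood of $x_m$ stays bounded. Therefore
\[
z_\omega:=\frac1{t_\omega}\Big(\sum_\pm\int_0^{x_a}\cG_\pm\,dt_\pm+\ln\Big|\frac{b_+}{b_-}\Big|\Big)\longrightarrow\cG_* .
\]
We fix $\omega$ with $b_\pm\ne0$ and $z_\omega>\kappa$, and a real $z^\sharp>z_\omega$ with $2z^\sharp-\Gamma\ge1$ on $\R_+$. From now on $z$ ranges over the rectangle
\[
\mathcal R=\{\kappa<\Re z<z^\sharp+1,\ |\Im z|<\pi/t_\omega+1\}.
\]

(3) \emph{Passage through the turning point.} Let
\[
\mu=\sqrt{\max(-Q,0)},\qquad\Psi(x)=\int_0^x\mu,\qquad\nu=(|Q|+k^{-2/3})^{1/2},
\]
and $|h|_x^2=\nu|h_1|^2+\nu^{-1}|h_2|^2+|\tilde h|^2$. Put $x_\pm=x_a\pm\epsilon$ with $\epsilon$ small. In this step the constants are independent of $\epsilon$, and $k$ is large depending on $\epsilon$.

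On $[0,x_-]$ we apply Lemma \ref{avg}. The eigenspaces of $\mathsf M$ are $A$-orthogonal, and $2\br_\pm^\top A\br_\pm'=-\br_\pm^\top A'\br_\pm$. Hence the coefficient of $\br_\pm$ in $v(x_-)$ is
\[
e^{ik\int_0^{x_-}m_\pm}\,b_\pm\exp\Big(\mp\int_0^{x_-}(z-\cG_\pm)\,dt_\pm\Big)+o(1),
\]
and $\tilde h(x_-)=O(1)$. In particular $|h(x_-)|_{x_-}=O(1)$.

On $[x_-,x_+]$ we compare \eqref{block} with the system obtained by deleting its last term. By Lemma \ref{airy}, the propagator of that system from $x$ to $x'\ge x$ has norm $O(e^{k(\Psi(x')-\Psi(x))})$ in the weighted norms. The deleted term has norm $O(1/\nu)$, and $\int_{x_-}^{x_+}dx/\nu\lesssim\sqrt\epsilon$. By Gronwall's inequality the two propagators from $x_-$ to $x_+$ differ by $O(\sqrt\epsilon\,e^{k\Psi(x_+)})$, and
\begin{equation}\label{upper}
|h(x_+)|_{x_+}\lesssim e^{k\Psi(x_+)}.
\end{equation}
Let $\mathbf h^1=(g_1,g_1'/(ik))$ be the decaying solution in Lemma \ref{airy}, and define the holomorphic function
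\[
I_k(z)=\det\big(\mathbf h^1,(h_1,h_2)\big)(x_+).
\]
For the unperturbed system this determinant is constant up to the phase $e^{ik\int m_0}$. So, up to that phase, $I_k$ equals the same determinant at $x_-$ plus $O(\sqrt\epsilon)$.

In the coordinates $(h_1,h_2)$ the vector $\br_\pm$ is a multiple of $(1,\mp\sqrt Q)$. Since $g_1$ is real, the two numbers $\det(\mathbf h^1,(1,\mp\sqrt Q))$ have the same modulus, and it is $\asymp Q^{1/4}$ at $x_-$. Using \eqref{rr} we obtain, with numbers $N_k\asymp1$ and real phases $\phi_\pm$ that do not depend on $z$,
\[
\frac{I_k(z)}{N_k}=\sum_\pm e^{i\phi_\pm}b_\pm\exp\Big(\mp\int_0^{x_a}(z-\cG_\pm)\,dt_\pm\Big)+O(\sqrt\epsilon).
\]
The zeros of the sum are simple, lie on $\Re z=z_\omega$, and have spacing $2\pi/t_\omega$. We now fix $\epsilon$ small. By Rouch\'e's theorem, which applies uniformly in the phases, for large $k$ there are points $z_k$ in a fixed compact subset of $\mathcal R$ such that
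\begin{equation}\label{inner}
I_k(z_k)=0,\qquad\text{while}\qquad|I_k(z^\sharp)|\gtrsim1 .
\end{equation}

(4) \emph{Growth across $(x_a,x_b)$.} Fix $X>x_b$ such that $\Gamma\le\kappa$ on $[X,\infty)$. The eigenvalues of $i\mathsf M$ have real part at most $\mu$. For any $\epsilon'>0$ we can therefore cover $[0,X]$ by finitely many intervals, on each of which $\Re(i\mathsf M)\le\mu+\epsilon'$ in a constant Hermitian norm. It follows that
\begin{equation}\label{crude}
|v(x')|\le e^{k(\Psi(x')-\Psi(x))+o(k)}|v(x)|\qquad(0\le x\le x'\le X,\ z\in\mathcal R).
\end{equation}
On a compact subinterval of $(x_a,x_b)$, diagonalize $\mathsf M$ smoothly. Let $h_u$ be the component on which $\Re(i\mathsf M)=\mu$, and let $h_r$ be the rest. Then
\[
|h_u|'\ge k\mu|h_u|-C|h|,\qquad|h_r|'\le C|h| .
\]
For fixed $c_1>0$ and large $k$, the cone $|h_u|\ge c_1|h_r|$ is thus forward invariant. Up to constants, solutions grow at least like $e^{k\Psi}$ inside the cone, and do not grow outside it. By Lemma \ref{airy}, the direction of $\mathbf h^1(x_+)$ tends to the decaying eigenvector, so
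\[
|I_k|\asymp e^{-k\Psi(x_+)}\big|h_u(x_+)+o(|h(x_+)|)\big| .
\]

For $z=z_k$, \eqref{inner} shows that the solution is outside the cone at $x_+$, hence on all of $[x_a+\epsilon/2,x_+]$. Using \eqref{crude} on the rest of $[0,X]$, we get for some $c_2>0$
\begin{equation}\label{small}
|v(X;z_k)|\le e^{k(\Psi(X)-c_2)} .
\end{equation}
For $z=z^\sharp$, \eqref{upper} and \eqref{inner} give $|h_u(x_+)|\gtrsim e^{k\Psi(x_+)}\gtrsim|h(x_+)|$. Hence $|v(x)|\gtrsim e^{k\Psi(x)}$ for each fixed $x\in(x_+,x_b)$. Moreover $|v'|\lesssim k|v|$, $J(0)=O(1)$, and $J'\le-|v|^2$ by \eqref{flux}. As $\Psi(x_b)=\Psi(X)>0$, we conclude that
\begin{equation}\label{large}
-J(X;z^\sharp)\ge e^{2k\Psi(X)-o(k)} .
\end{equation}

(5) \emph{The stability function.} Let $\Pi_-$ be the component along the eigenvector of $A$ for $u-c<0$, and let $\Pi_+$ be the remaining components. For $\Re z>\kappa$, consider solutions on $[X,X']$ with $\Pi_-v(X')=0$. By \eqref{flux},
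\[
\int_X^{X'}|v|^2+|\Pi_-v(X)|^2\lesssim|\Pi_+v(X)|^2,
\]
uniformly in $k$, $z$ and $X'$. So $\Pi_+v(X)$ can be prescribed, and letting $X'\to\infty$ gives an $L^2$ solution on $[X,\infty)$. Every $L^2$ solution has $J(X)\ge0$, because $J$ is nonincreasing and integrable. It is thus determined by $\Pi_+v(X)$. Consequently the $L^2$ solutions are exactly those with $\Pi_-v(X)=\ell_k(z)\Pi_+v(X)$, where $\ell_k$ is uniformly bounded, and is holomorphic by Montel's theorem. Define
\[
V_k(z)=\Pi_-v(X;z)-\ell_k(z)\Pi_+v(X;z).
\]
By Lemma \ref{fred} with $s=0$, a zero of $V_k$ gives a point of $Z$.

By \eqref{crude}, $|V_k|\le e^{k\Psi(X)+\epsilon_kk}$ on $\mathcal R$ for some $\epsilon_k\to0$. The vector $v(X;z)$ lies within $|V_k(z)|$ of a vector with $J\ge0$, so $-J(X)\lesssim|v(X)||V_k|$. Together with \eqref{crude} and \eqref{large}, this gives
\[
|V_k(z^\sharp)|\ge e^{k\Psi(X)-o(k)} .
\]
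Suppose that $V_k$ has no zero in $\mathcal R$ along a sequence $k\to\infty$. Then $k\Psi(X)+\epsilon_kk-\ln|V_k|$ is a nonnegative harmonic function on $\mathcal R$, and it is $o(k)$ at $z^\sharp$. By Harnack's inequality it is $o(k)$ at $z_k$, which contradicts \eqref{small}. So $Z$ contains points with $\Re\tau>\kappa$. Since $\kappa<\cG_*$ was arbitrary, the proof is complete.
\end{proof}

\section{Weighted energy inequalities}\label{s:en}

We return to a general wave satisfying (A1)--(A3). The constants in this section do not depend on the final time $T$.

\begin{lem}\label{L2}
There are $\varepsilon_0,\lambda_0,C>0$ with the following property. If $\|W^*\|_{\rm Lip}\le\varepsilon_0$, $\lambda\ge\lambda_0$ and $[F]_{0,\lambda}<\infty$, then
\begin{equation}\label{lp}
(L[W^*]w,\cB W)=F\qquad(t\le T)
\end{equation}
has exactly one solution with $\tn W_{0,\lambda}<\infty$, and
\begin{equation}\label{e0}
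\tn W_{0,\lambda}\le C[F]_{0,\lambda}.
\end{equation}
If $W^*$ has bounded derivatives of all orders and $F\in\cS_T$, then $W\in\cS_T$.
\end{lem}

\begin{proof}
In a thin strip along $x=0$, $L[W^*]$ agrees with an operator to which Lemma \ref{majda} applies. Away from $x=0$ it agrees with a symmetrizable operator on the whole space, whose inverse has norm $O(1/\lambda)$ for $\|\cdot\|_{0,\lambda}$. Let $1=\chi_1(x)+\chi_2(x)$ be a corresponding partition of unity. We apply the two estimates to $(\chi_1w,\varphi)$ and $\chi_2w$. The commutators are $O(|w|)$ and are absorbed for large $\lambda$. This gives \eqref{e0} and uniqueness.

For existence, solve the two problems with the data $(\chi_1f,g)$ and $\chi_2f$. Multiply the interior unknowns by slightly wider cut-offs and add them. The result solves \eqref{lp} with an error of norm $O(\lambda^{-1})[F]_{0,\lambda}$, which a Neumann series removes. For smooth coefficients the same construction works at any level $s$ once $\lambda$ is large enough. By uniqueness the solution does not depend on $s$ or $\lambda$, which proves the last assertion.
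\end{proof}

Note that $\|\nabla\Phi\|_{s,\lambda}\lesssim|\varphi|_{s+1,\lambda}$. So, after enlarging $\lambda_0$ and $C$, the estimate \eqref{e0} tolerates additional terms in \eqref{lp} that are bounded pointwise by
\begin{equation}\label{tol}
C_1(|w|+|\nabla\Phi|)+\varepsilon_1\lambda|w|\quad\text{in }x>0,\qquad
\varepsilon_1(|\nabla\varphi|+\lambda|\varphi|)\quad\text{on }x=0,
\end{equation}
where $C_1$ is any fixed constant and $\varepsilon_1$ is a small constant. In particular,
\begin{equation}\label{lin0}
\tn W_{0,\lambda_0}\le C[\cN'(0)W]_{0,\lambda_0}\quad\text{whenever }\tn W_{0,\lambda_0}<\infty .
\end{equation}

\begin{lem}\label{Hs}
Let $s\ge d+3$. In Lemma \ref{L2}, let $W\in\cS_T$, and suppose that $(w^*,\nabla\Phi^*)$ has norm at most $1$ in $W^{s,\infty}+H^s$ on $\{t<T,\,x>0\}$. Then
\[
\tn W_{s,\lambda}\le C_s[F]_{s,\lambda}
\]
for $\lambda$ larger than a constant that depends only on $s$ and the wave.
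\end{lem}

\begin{proof}
Apply \eqref{e0} to $\lambda^{s-|a|}\partial^a(\chi_1w,\varphi)$ for derivatives $\partial^a$ in $(t,y)$, and to $\lambda^{s-|a|}(\partial^a(\chi_2w),0)$ for all derivatives, with $|a|\le s$. The operator $\cB$ has constant coefficients, and the interior commutators are bounded by Lemma \ref{prod}. So the norms $\tn\cdot_{0,\lambda}$ of these quantities are at most $C_s([F]_{s,\lambda}+\lambda^{-1/2}\|w\|_{s,\lambda})$. The coefficient of $\partial_x$ is invertible on the support of $\chi_1$. We solve the equation there for $\partial_x(\chi_1w)$ and use induction on the number of $x$-derivatives, again with Lemma \ref{prod}. This yields
\[
\tn W_{s,\lambda}\le C_s\big([F]_{s,\lambda}+\lambda^{-1/2}\|w\|_{s,\lambda}\big),
\]
and the last term is absorbed for large $\lambda$.
\end{proof}

\begin{pro}\label{uniq}
After decreasing $\varepsilon_0$, there is $c_*>0$ such that the following holds for $\|W\|_{\rm Lip},\|W'\|_{\rm Lip}\le\varepsilon_0$.
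\begin{enumerate}
\item[(1)] If $\cN(W)=\cN(W')$ for $t\le T$ and $\tn{W-W'}_{0,\lambda_0}<\infty$, then $W=W'$ for $t\le T$.
\item[(2)] If $\tn W_{0,\lambda_0}<\infty$ and $\cN(W)$ is supported in $\{t\ge t_1,\ \max(x,|y|)\le R\}$ with $R\ge1$, then $W$ is supported in $\{t\ge t_1,\ \max(x,|y|)\le R+c_*(t-t_1)\}$.
\end{enumerate}
\end{pro}

\begin{proof}
The difference $W-W'$ solves \eqref{lp} with $W^*=W$ and $F=\cN(W)-\cN(W')$, up to terms of the form \eqref{tol}. This proves (1).

In (2), part (1) with $W'=0$ shows that $W=0$ for $t\le t_1$. For $l>0$ let
\[
\psi=\min\{l,\ (\max(x,|y|)-R)_+/c_*\}.
\]
This function vanishes on the support of $\cN(W)$, and it does not depend on $x$ on the support of $\chi$. If $c_*$ is large, then $e^{\lambda\psi}W$ solves \eqref{lp} with $F=\cN(W)$, again up to terms of the form \eqref{tol}. Hence
\[
\tn{e^{\lambda\psi}W}_{0,\lambda}\lesssim[\cN(W)]_{0,\lambda}\lesssim e^{\lambda(T-t_1)} .
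\]
Letting $\lambda\to\infty$ shows that $W=0$ where $\psi>t-t_1$. Now take $l>T-t_1$.
\end{proof}

\section{Construction of approximate solutions for the nonlinear problem}\label{s:app}

Fix $\sigma\in(\Lambda/2,\Lambda)$, and take $K$, $\mathbb B_0$ and $\tau(\xi)$ from Proposition \ref{modes}. Let $\mathfrak m$ be the measure on $K$ obtained by adding the image of Lebesgue measure on $\mathbb B_0$ under $\xi\mapsto(\tau(\xi),\xi)$ to its conjugate. If $d=1$, use the unit mass in place of Lebesgue measure. We start from
\begin{equation}\label{W1}
W_1=(w_1,\varphi_1)=\int_Ke_\zeta W_\zeta\,d\mathfrak m(\zeta).
\end{equation}
If $\tau(\xi)$ and $W_\zeta$ were frozen at the centre of $\mathbb B_0$, this would be a real periodic mode multiplied by a wide envelope, as in \cite{JJJ}. Letting them vary makes $W_1$ an exact solution of the linearized problem.

\begin{pro}\label{approx}
There is a smooth real $W^{\rm a}$ on $t\le0$ such that, for all $s$ and $j$,
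\begin{equation}\label{ap1}
\|\partial_t^jW^{\rm a}(t)\|_s\lesssim e^{\sigma t},\qquad\|\partial_t^j(W^{\rm a}-W_1)(t)\|_s\lesssim e^{2\sigma t},
\end{equation}
and all derivatives of $\cN(W^{\rm a})$ are $O(e^{bt})$ in $L^2$ as $t\to-\infty$, for every $b$. Moreover, there are $c_3>0$ and a sequence of times $T\to-\infty$ along which
\begin{equation}\label{ap2}
\|\partial_t\varphi_1(T)\|_{L^2}\ge c_3e^{\Lambda T}\qquad\text{and, if }d\ge2,\qquad\|\nabla_y\varphi_1(T)\|_{L^2}\ge c_3e^{\Lambda T}.
\end{equation}
\end{pro}

\begin{proof}
Let $\sum_{j\ge1}\cN_j(W,\dots,W)$ be the Taylor series of $\cN$ at $0$. Each $\cN_j$ is a real $j$-linear differential expression whose coefficients depend only on $x$ and have bounded derivatives. In the interior, $\varphi$ enters only through $\chi\varphi$. We solve
\begin{equation}\label{hier}
\cN'(0)W_k=-\sum_{j=2}^k\ \sum_{k_1+\dots+k_j=k}\cN_j(W_{k_1},\dots,W_{k_j}),\qquad k\ge2,
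\end{equation}
in the form
\begin{equation}\label{Wk}
W_k=\int_{K^k}e_{\zeta_1+\dots+\zeta_k}\,\widehat W_k(\zeta_1,\dots,\zeta_k)\,d\mathfrak m(\zeta_1)\cdots d\mathfrak m(\zeta_k),
\end{equation}
where $\widehat W_k:K^k\to H^s(\R_+)\times\C$ is continuous for every $s$.

For $k=1$, \eqref{Wk} is \eqref{W1}. If $W_1,\dots,W_{k-1}$ have the form \eqref{Wk}, then so does the right side of \eqref{hier}, with a continuous amplitude $\widehat F_k$ taking values in $H^s\times\C^N$. Since
\[
\Re(\tau_1+\dots+\tau_k)\ge2\sigma>\Lambda,
\]
the operator $\cT(\zeta_1+\dots+\zeta_k)$ is invertible by Lemma \ref{fred}, and its inverse is continuous on $K^k$. We set $(v,\varphi)=\cT^{-1}\widehat F_k$ and $\widehat W_k=(v+\varphi\chi\bar U',\varphi)$. Conjugating all the $\zeta_i$ conjugates $\widehat W_k$, so $W_k$ is real.

For fixed $\zeta_2,\dots,\zeta_k$, the integral in $\zeta_1$ is a sum of two Fourier integrals in $y$ over bounded sets. Plancherel's theorem in this variable and Minkowski's inequality in the others give
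\[
\|\partial_t^jW_k(t)\|_s\le C_{j,k,s}\,e^{k\sigma t}\qquad(t\le0).
\]
We sum the series by Borel's method. Let $\vartheta$ be smooth, with $\vartheta=0$ on $(-\infty,-2]$ and $\vartheta=1$ on $[-1,\infty)$, and put
\[
W^{\rm a}=\sum_{k\ge1}\big(1-\vartheta(t-t_k)\big)W_k .
\]
Choose $t_k\to-\infty$ so fast that, for $j,s\le k$, the $j$-th time derivative of the $k$-th term has norm $\|\cdot\|_s$ at most $2^{-k}e^{(k-1)\sigma t}$. Then $W^{\rm a}-\sum_{k\le l}W_k=O(e^{(l+1)\sigma t})$ in all these norms, for every $l$. This gives \eqref{ap1}. Taylor's formula and \eqref{hier} then give $\cN(W^{\rm a})=O(e^{(l+1)\sigma t})$, with all derivatives.

Finally, $\varphi_1=2\Re\int_{\mathbb B_0}e^{\tau(\xi)t+i\xi\cdot y}d\xi$, where $\sigma\le\Re\tau(\xi)\le\Lambda$. If $d\ge2$, the balls $\mathbb B_0$ and $-\mathbb B_0$ are disjoint, and Plancherel's theorem gives \eqref{ap2} for all $T\le0$. If $d=1$, take the times $T$ at which $\tau e^{\tau T}$ is real.
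\end{proof}

\section{Error estimates}\label{s:err}

\begin{pro}\label{error}
For each integer $s\ge d+3$ there are $\lambda_s\ge\lambda_0$, $\varepsilon_s>0$ and $C_s$, independent of $T$, with the following property. Let $W^0$ be real and smooth on $t\le T$, with bounded derivatives of all orders, and let $F\in\cS_T$ be real. If
\[
\|w^0\|_{W^{s+1,\infty}}+\|\varphi^0\|_{W^{s+2,\infty}}\le\varepsilon_s,\qquad[F]_{s,\lambda_s}\le\varepsilon_s,
\]
then there is a real $W^{\rm d}$ on $t\le T$ such that
\[
\cN(W^0+W^{\rm d})=\cN(W^0)+F,\qquad\tn{W^{\rm d}}_{s,\lambda_s}\le C_s[F]_{s,\lambda_s},\qquad\|W^0+W^{\rm d}\|_{\rm Lip}\le\varepsilon_0 .
\]
\end{pro}

\begin{proof}
Put $U^0=\bar U+w^0$. Then
\[
\cN(W^0+W)-\cN(W^0)=(L[W^0+W]w,\cB W)+\mathbf R(W),
\]
where the interior and boundary parts of $\mathbf R(W)$ are
\begin{gather*}
(L[W^0+W]-L[W^0])U^0-G(U^0+w)+G(U^0),\\
\int_0^1\big(\cH'(0)-\cH'(\nabla\varphi^0+b\nabla\varphi)\big)\,db\ \nabla\varphi .
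\end{gather*}
The weighted norms dominate the unweighted ones, since $e^{-\lambda(t-T)}\ge1$. Suppose that $\tn W_{s,\lambda}$ is small. The interior part is $(w,\nabla\Phi)$ times a matrix that is bounded in $W^{s,\infty}+H^s$. In the boundary part the matrix has norm $O(\varepsilon_s+\tn W_{s,\lambda})$. Lemma \ref{prod} gives, uniformly in $\lambda$,
\begin{equation}\label{R}
[\mathbf R(W)]_{s,\lambda}\lesssim\big(\lambda^{-1/2}+\varepsilon_s+\tn W_{s,\lambda}\big)\tn W_{s,\lambda}.
\end{equation}

Starting from $W^{(0)}=0$, define $W^{(j+1)}\in\cS_T$ by Lemma \ref{L2} as the solution of
\[
\big(L[W^0+W^{(j)}]w^{(j+1)},\ \cB W^{(j+1)}\big)=F-\mathbf R(W^{(j)}).
\]
Take $\lambda=\lambda_s$ large and then $\varepsilon_s$ small. By Lemma \ref{Hs}, \eqref{R} and induction, $\tn{W^{(j)}}_{s,\lambda}\le C_s[F]_{s,\lambda}$ for all $j$. Sobolev's inequality then gives $\|W^0+W^{(j)}\|_{\rm Lip}\le\varepsilon_0$, so the iteration is well defined.

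Subtract consecutive equations. Because $\nabla w^{(j)}$ is bounded, the interior source is bounded pointwise by a constant times $|w^{(j)}-w^{(j-1)}|+|\nabla\Phi^{(j)}-\nabla\Phi^{(j-1)}|$. The boundary source is $O(\varepsilon_s)|\nabla\varphi^{(j)}-\nabla\varphi^{(j-1)}|$. Thus \eqref{e0} yields
\[
\tn{W^{(j+1)}-W^{(j)}}_{0,\lambda}\lesssim(\lambda^{-1/2}+\varepsilon_s)\,\tn{W^{(j)}-W^{(j-1)}}_{0,\lambda}.
\]
The sequence converges at level $0$ and is bounded at level $s$. By interpolation it converges at level $s-1$, and its limit is the required $W^{\rm d}$.
\end{proof}

\section{Existence of escape times}\label{s:esc}

We now prove Theorem \ref{main}. Let $T$ be a sufficiently negative time from the sequence in \eqref{ap2}, and let $t_0\le T$. With $\vartheta$ as in Section \ref{s:app}, put
\[
W^0=\vartheta(t-t_0)W^{\rm a},\qquad F^0=\cN(W^0)-\vartheta(t-t_0)\cN(W^{\rm a}).
\]
Then $F^0\in\cS_T$ is supported in $t_0-2\le t\le t_0-1$. Let $\chi_R(x,y)=\chi_*(x/R,y/R)$, where $\chi_*$ is smooth, equals $1$ near $0$, and is supported in the unit ball. Define
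\[
F=-\vartheta(t-t_0)\cN(W^{\rm a})-(1-\chi_R)F^0,\qquad\text{so that}\qquad\cN(W^0)+F=\chi_RF^0 .
\]
We also allow $t_0=-\infty$, which means $W^0=W^{\rm a}$ and $F^0=0$. By Proposition \ref{approx}, for each $s$ and each final time $T'\le T$,
\begin{equation}\label{F}
\limsup_{R\to\infty}\,[F]_{s,\lambda_s}\le C_se^{2\sigma T'},
\end{equation}
with $C_s$ independent of $t_0$, $T$ and $T'$.

(1) \emph{The solution.} By \eqref{ap1} and \eqref{F}, Proposition \ref{error} applies with $s=s_1$ on $t\le T$, provided that $T$ is negative enough, independently of $t_0$, and that $R$ is large, depending on $t_0$. We obtain $W=W^0+W^{\rm d}$ with
\begin{equation}\label{sol}
\cN(W)=\chi_RF^0,\qquad\tn{W^{\rm d}}_{s_1,\lambda_{s_1}}\le Ce^{2\sigma T},\qquad\|W\|_{\rm Lip}\le Ce^{\sigma T}\le\min(\eta,\varepsilon_0).
\end{equation}
Thus $W$ solves \eqref{N} for $t_0-1\le t\le T$. In particular, its value at $t_0$ satisfies the compatibility conditions at the front. If $t_0$ is finite, Proposition \ref{uniq}(2) shows that $W$ has compact support.

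(2) \emph{The lower bound at time $T$.} We have $D_{\rm n}-D=-\varphi_t+O(|\nabla\varphi|^2)$. By \eqref{ap1}, \eqref{sol} and the trace theorem,
\[
\|(D_{\rm n}-D+\partial_t\varphi_1)(T)\|_{L^2}+\|\nabla_y(\varphi-\varphi_1)(T)\|_{L^2}\le C_2e^{2\sigma T},
\]
where $C_2$ is independent of $T$ and $t_0$. Since $2\sigma>\Lambda$, we can fix $T$ so that $C_2e^{2\sigma T}\le c_3e^{\Lambda T}/4$. We then fix a ball $\mathbb B$ on which the norms in \eqref{ap2} are at least $c_3e^{\Lambda T}/2$. The first and third quantities in \eqref{escape} are now at least $c_3e^{\Lambda T}/4$.

Taking $v=0$ and $\Re\tau\downarrow0$ in (A3) shows that $\cH'(0)$ is injective on $\R^d$. As $\nabla\varphi$ is small, it follows that
\[
\big|w|_{x=0}\big|\gtrsim|\nabla\varphi|\gtrsim|D_{\rm n}-D| .
\]
So \eqref{escape} holds at time $T$, with an $\varepsilon$ that does not depend on $t_0$.

(3) \emph{Smallness at early times.} Let $s\ge s_1$, and let $T'\le T$ be negative enough, depending on $s$ but not on $t_0$. For large $R$, Proposition \ref{error} also applies at level $s+1$ on $t\le T'$. By Proposition \ref{uniq}(1) it produces the restriction of the same $W$. Hence \eqref{ap1}, \eqref{F} and the trace theorem give
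\begin{equation}\label{early}
\|W(T')\|_s\le C_s'e^{\sigma T'} .
\end{equation}

For $t_0=-\infty$ the parameter $R$ plays no role, and \eqref{early} holds for all sufficiently negative $T'$. Translating $T$ to $0$ proves part (2) of the theorem.

For part (1), define $t_0$ by $C_s'e^{\sigma t_0}=\delta$ and use \eqref{early} with $T'=t_0$. After translating $t_0$ to $0$, the lower bound \eqref{escape} is reached at
\[
T^\delta=T-t_0=\sigma^{-1}\ln\big(C_s'e^{\sigma T}/\delta\big).
\]
This completes the proof of Theorem \ref{main} and, by Proposition \ref{spec}, that of Theorem \ref{CJ}. \qed

\appendix
\section{Analysis tools}

\begin{lem}[Majda \cite{Ma}, M\'etivier \cite{Me}; see also {\cite[Chapter 12]{BS}}]\label{majda}
Assume (A3). There is a neighbourhood $\mathcal O$ of $(\bar U(0),0)$ with the following property. Let $L$ be the operator \eqref{L} with $(U,\nabla\Phi)$ replaced by any Lipschitz function with values in $\mathcal O$. There are $\lambda_0$ and $C$, depending only on a bound for the Lipschitz constant, such that for $\lambda\ge\lambda_0$ and $[F]_{0,\lambda}<\infty$, the problem $(Lw,\cB W)=F$ on $t\le T$ has exactly one solution with $\tn W_{0,\lambda}<\infty$, and
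\[
\tn W_{0,\lambda}\le C[F]_{0,\lambda}.
\]
If the coefficients have bounded derivatives of all orders, the same holds with any index $s$ in place of $0$, with $\lambda_0$ and $C$ depending on $s$ and on the coefficients.
\end{lem}

The cited theory applies because \eqref{prim} is symmetrizable, its characteristics have constant multiplicity, and the front is noncharacteristic. It is stated for unknowns on both sides of the shock and for $t\in\R$. Here all upstream characteristics run into the front, so the upstream unknown vanishes when its source does. The version on $t\le T$ follows from the causality of the solution operator.

\begin{lem}\label{prod}
Let $s>(d+1)/2+1$, and let $\|b\|$ be the norm of $b$ in $W^{s,\infty}+H^s$ on $\{t<T,\,x>0\}$. Uniformly in $\lambda\ge1$, for $|a|\le s$ and any first order derivative $\partial$,
\[
\|bw\|_{s,\lambda}+\lambda^{s-|a|}\|[\partial^a,b]\partial w\|_{0,\lambda}\lesssim\|b\|\,\|w\|_{s,\lambda}.
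\]
The same holds on $x=0$.
\end{lem}

\begin{proof}
Use Leibniz' rule and put the weight on the factor containing $w$. Then apply the continuity of multiplication $H^i\times H^j\to L^2$, valid for $i,j\ge0$ with $i+j>(d+1)/2$.
\end{proof}

\begin{lem}\label{avg}
On a compact interval consider $h'=(ik\mathsf D(x)+\mathsf F(x,z))h$. Suppose that $\mathsf D=\operatorname{diag}(m_jI)$ with smooth, real, everywhere distinct $m_j$, and that $\mathsf F$ is bounded in $C^1$ uniformly in $z$. Then deleting the off-diagonal blocks of $\mathsf F$ changes the propagator by $O(1/k)$.
\end{lem}

\begin{proof}
Substitute $h=(I+k^{-1}\mathsf F_1)\hat h$, where the $(j,l)$ block of $\mathsf F_1$ is $i\mathsf F_{jl}/(m_j-m_l)$ for $j\ne l$ and zero for $j=l$. The resulting system differs from the block diagonal one by $O(1/k)$. Since $ik\mathsf D$ is skew-Hermitian, Gronwall's inequality gives the claim.
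\end{proof}

\begin{lem}\label{airy}
Let $Q$ be smooth and real on $[0,x_m]$, positive on $[0,x_a)$ and negative on $(x_a,x_m]$, with $Q'(x_a)\ne0$. Define $\mu$, $\Psi$ and $|\cdot|_x$ as in the proof of Proposition \ref{spec}. For large $k$, the equation $g''+k^2Qg=0$ has real solutions $g_1,g_2$ such that the vectors $\mathbf h^j=(g_j,g_j'/(ik))$ satisfy
\[
|\det(\mathbf h^1,\mathbf h^2)|=1,\qquad|\mathbf h^1|_x\asymp e^{-k\Psi(x)},\qquad|\mathbf h^2|_x\asymp e^{k\Psi(x)},
\]
uniformly in $x$ and $k$. Moreover $g_1'/(kg_1)\to-\mu$ at each fixed point of $(x_a,x_m)$.
\end{lem}

This is the uniform Airy approximation at a simple turning point \cite[Chapter 11, Theorem 3.1]{O}, with $g_1$ and $g_2$ corresponding to $\mathrm{Ai}$ and $\mathrm{Bi}$. The lower bounds follow from the upper bounds and the value of the determinant.

\end{document}
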